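\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{SL(2,\R)}
\newcommand{\SO}{SO(2,\R)}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}[1]{\|#1\|_{\T}}
\newcommand{\DC}{\mathrm{DC}_\al}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{The regularity threshold for rotations-reducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every irrational frequency and every H\"older--Zygmund class, we give a necessary and sufficient condition on the fibered rotation number for all $\SL$ cocycles near a constant rotation to be rotations-reducible, and we find the exact loss of derivatives. For almost every rotation number, $C^{1+\delta}$ is enough and $C^1$ is not. The same threshold governs the persistence, for all frequencies, of absolutely continuous spectrum for quasi-periodic Schr\"odinger operators.
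\end{abstract}

\subsection*{Introduction}

Let $\T=\R/\Z$. An irrational number $\al$ and a continuous map $A:\T\to\SL$ define the quasi-periodic cocycle
\[
(\al,A):\T\times\R^2\to\T\times\R^2,\qquad (x,y)\mapsto(x+\al,A(x)y).
\]
Write $R_\theta$ for the rotation of angle $2\pi\theta$. For $A$ homotopic to the identity, the cocycle is \emph{rotations-reducible} if there are continuous maps $B:\T\to\SL$ and $\phi:\T\to\R$ with
\begin{equation}\label{conj}
B(x+\al)A(x)B(x)^{-1}=R_{\phi(x)}.
\end{equation}
To go on and make $\phi$ constant, one has to solve a cohomological equation, which is in general impossible when $\al$ is Liouville.

The local theory for Diophantine $\al$ goes back to Dinaburg and Sinai \cite{DS} and Eliasson \cite{E}. Avila, Fayad and Krikorian \cite{AFK} showed that, for analytic cocycles close to a constant, \eqref{conj} can be solved with no condition on $\al$, for a large set of rotation numbers. See \cite{HY} for another approach and \cite{CGYZ} for ultradifferentiable classes. The closest earlier work is that of Argentieri and Fayad \cite{AF}, who reached finite regularity. They obtain a conjugacy that is $C^{r_0}$-close to the identity, for $r_0\ge200$, from smallness in $C^{50r_0}$. Their theorem thus asks for at least $10^4$ derivatives. We determine here how many are needed.

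If $A$ is homotopic to the identity, its action on the angles $\omega\in\R/\Z$ of vectors lifts to a map $(x,\omega)\mapsto(x+\al,\omega+f(x,\omega))$ of $\T\times\R$. The Birkhoff averages of $f$ converge uniformly to a constant, whose class modulo $1$ is the \emph{fibered rotation number} $\rho(\al,A)$. With $\dt{\cdot}$ the distance to $\Z$, we set, for $\rho\in\T$,
\[
D_l=\max_{|k|\le 2^l}\frac1{\dt{2\rho-k\al}}\in[2,\infty],\qquad
\Sigma_r(\al,\rho)=\sum_{l\ge0}2^{-lr}D_l ,
\]
\[
\DC(\gamma,\tau)=\{\rho:\ \dt{2\rho-k\al}\ge\gamma\max(1,|k|)^{-\tau}\text{ for all }k\in\Z\}.
\]
For $r>0$, $(\Lambda^r,\|\cdot\|_r)$ is the H\"older--Zygmund space. It equals $C^r$ if $r$ is not an integer and contains $C^r$ otherwise. The uniform norm is $|\cdot|_0$.

\begin{theorem}\label{t1}
For $r>1$ there are $c,C>0$, depending only on $r$, with the following property. Let $\al$ be irrational, let $A\in\Lambda^r(\T,\SL)$ be homotopic to the identity, and let $R\in\SO$. Put $\rho=\rho(\al,A)$ and $\ep=\|A-R\|_r$. If
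\[
\Sigma_r(\al,\rho)<\infty\quad\text{and}\quad \ep\,\Sigma_r(\al,\rho)\le c,
\]
then \eqref{conj} has a continuous solution with $|B-I|_0\le C\ep\,\Sigma_r(\al,\rho)$ and $\|\phi-\rho\|_r\le C\ep$. Moreover:
\begin{enumerate}
\item[(i)] If $\rho\in\DC(\gamma,\tau)$ with $\tau<r$, then $\|B-I\|_{r-\tau}\le C(r,\tau)\,\ep/\gamma$.
\item[(ii)] If $A\in\Lambda^s$ with $s\ge r$, then $\phi\in\Lambda^s$, and $B\in\Lambda^{s-\tau}$ whenever $\rho\in\DC(\gamma,\tau)$ with $\tau<s$. If $A$ is $C^\infty$, so are $B$ and $\phi$.
\end{enumerate}
\end{theorem}

Neither the arithmetic condition nor the loss of derivatives can be improved.

\begin{theorem}\label{t2}
Let $\al$ be irrational and $\rho\in\T$. In each case below there are cocycles $(\al,A)$ with rotation number $\rho$ and with $A$ arbitrarily close to $R_\rho$, as follows.
\begin{enumerate}
\item[(i)] If $r>0$ and $\Sigma_r(\al,\rho)=\infty$: $A$ is close in $\Lambda^r$ and its iterates are unbounded, so it is not rotations-reducible.
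\item[(ii)] If $p\in\{1,2,\dots,\infty\}$ and $\rho\notin\DC(\gamma,m)$ for all $\gamma>0$ and all integers $1\le m\le p$: $A$ is close in $C^p$ and its iterates are unbounded.
\item[(iii)] If $r>\tau>0$ and $\liminf_{|k|\to\infty}|k|^\tau\dt{2\rho-k\al}<\infty$: $A$ is close in $\Lambda^r$ and \eqref{conj} has no solution with $B\in\Lambda^s$, $s>r-\tau$.
\end{enumerate}
\end{theorem}

\head{Finite regularity.} The two theorems, with Lemma \ref{arith} below, give the following answer.

\begin{corollary}\label{cor}
Let $\al$ be irrational, $\rho\in\T$ and $r>0$. All cocycles with rotation number $\rho$ in some $\Lambda^r$ neighborhood of $R_\rho$ are rotations-reducible if and only if $\Sigma_r(\al,\rho)<\infty$. This holds for almost every $\rho$ if $r>1$, and for no $\rho$ if $r\le1$.
\end{corollary}

For $\tau>1$ the complement of $\DC(\gamma,\tau)$ has measure $O(\gamma)$, uniformly in $\al$. So the main theorem of \cite{AF} holds for every $r_0\ge0$, with $50r_0$ replaced by $r_0+1+\delta$ for any $\delta>0$. It fails in the classical $C^1$ topology for every $\al$. Indeed, Kim \cite{Kim} proved that $\liminf_k k\dt{k\al-\theta}=0$ for every irrational $\al$ and almost every $\theta$, so Theorem \ref{t2}(ii) applies with $p=1$ to almost every $\rho$. In the $C^\infty$ topology, the exact condition is that $\rho$ belong to some $\DC(\gamma,\tau)$.

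\head{The Diophantine case.} Suppose that $\rho\in\DC(\gamma,\tau)$, that $\dt{k\al}\ge\gamma'|k|^{-\tau'}$ for $k\ne0$, and that $r>\max(\tau,\tau')$. No derivative is lost on $\phi$, so Theorem \ref{t1} and Lemma \ref{bohr} give a conjugacy to a constant of class $\Lambda^{r-\max(\tau,\tau')}$. For comparison, Cai, Lv and Wang \cite{CLW} need $r>14\tau'+2$ and lose more than $10\tau'+3$ derivatives. Their theorem is of Eliasson type, with a smallness condition independent of $\rho$, and it allows several frequencies. It is not contained in ours.

\head{Applications to Schr\"odinger operators.} A potential $v:\T\to\R$ defines operators and cocycles
\[
(H_xu)_n=u_{n+1}+u_{n-1}+v(x+n\al)u_n,\qquad
A_{v,E}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
\]
Let $L(E)$ be the Lyapunov exponent of $(\al,A_{v,E})$. The next result was obtained in \cite{AFK} for analytic potentials and in \cite{AF} for $C^\infty$ ones.

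\begin{theorem}\label{t3}
Let $r>1$, $v\in\Lambda^r(\T,\R)$, and let $\al$ be irrational.
\begin{enumerate}
\item[(i)] For almost every $E$, either $L(E)>0$, or $(\al,A_{v,E})$ is rotations-reducible with $B\in\Lambda^s$ for all $0<s<r-1$.
\item[(ii)] There is $\ep_0(r)>0$ such that, if $v$ is $\ep_0$-close to a constant in $\Lambda^r$, then $(\al,A_{v,E})$ is rotations-reducible for a set of $E$ of positive measure, and every $H_x$ has some absolutely continuous spectrum.
\end{enumerate}
\end{theorem}

By (i), all solutions of $H_xu=Eu$ are bounded for almost every $E$ in the essential support of the absolutely continuous spectrum. This is the Schr\"odinger conjecture, which is false for general ergodic potentials \cite{A}. It therefore holds for all one-frequency potentials of class $C^{1+\delta}$. Part (ii) is false in $C^1$:

\begin{theorem}\label{t4}
For a residual set of $(\al,v)\in\T\times C^1(\T,\R)$, one has $L(E)>0$ for almost every $E$, and no $H_x$ has absolutely continuous spectrum.
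\end{theorem}

Avila and Damanik \cite{AD} proved this for generic continuous potentials and any given irrational frequency. We do not decide whether Theorem \ref{t3}(i) fails in $C^1$, nor what regularity Theorem \ref{t3}(ii) requires at a prescribed Diophantine frequency.

\head{New ingredients and outline of the proof.} We do not use the ``cheap trick'' of \cite{AFK,AF}. Following Moser's smoothing method, we approximate $A$ by maps that are analytic on strips of width $2^{-j}$. At each step we solve approximately the linearized equation
\begin{equation}\label{twist}
e^{-4\pi i\phi(x)}y(x+\al)-y(x)=f(x).
\end{equation}
For Liouville $\al$, the oscillating part of $\phi$ is neither a small coboundary nor small compared with the divisors $\dt{2\rho-k\al}$. But a coboundary does no harm if its transfer function has bounded imaginary part on the strip, however large it is. This observation appears in the analytic setting in \cite{KWYZ}.

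The new point is that the arithmetic of $\rho$ alone tells us how to split $\phi$. Let $d(N)=\min_{|k|\le N}\dt{2\rho-k\al}$. Euclidean division gives
\[
d(q)\le d(N)+\frac Nq\dt{q\al}\qquad(1\le q\le N).
\]
If $d(q)<2d(N)$, the $q$-th mode of $\phi$ is small compared with all the divisors up to order $N$. Otherwise $\dt{q\al}\ge qd(q)/2N$, and this mode is a harmless coboundary on a strip of width $1/N$. Both estimates are controlled by the same series $\Sigma_r$, and no subsequence of convergents has to be chosen.

Theorem \ref{t2} is an Anosov--Katok construction; see \cite{KXZ} for others in this setting. Theorem \ref{t3} follows the reduction to the local case of \cite{AFK}, based on the convergence of renormalization of Avila and Krikorian \cite{AK1,AK2}, which we prove in the H\"older class we need. Theorem \ref{t4} combines the semicontinuity argument of \cite{AD} with a sequence of periodic approximations. Each of $n$ steps of size $a$ removes a proportion of order $a$ of the zero-exponent set, while the total cost in $C^1$ is only of order $a\sqrt n$.

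\head{Plan of the paper.} Section \ref{s2} states the inductive step and deduces Theorem \ref{t1} from it. Equation \eqref{twist} is solved in Section \ref{s3}, and the inductive step is proved in Section \ref{s4}. Theorems \ref{t2}, \ref{t3} and \ref{t4} are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}. The Appendix contains three elementary lemmas.

\section{Notations and definitions}

We write $A^{(n)}(x)=A(x+(n-1)\al)\cdots A(x)$, and $p_n/q_n$ for the convergents of $\al$. Matrices carry the operator norm, and $|K|$ is the Lebesgue measure of a set $K$.

The rotation number is continuous in $A$ and invariant under conjugacies homotopic to the identity. Its definition gives, for continuous $\phi:\T\to\R$,
\begin{equation}\label{lip}
\dt{\rho(\al,A)-\hat\phi(0)}\le C|A-R_\phi|_0 .
\end{equation}

For $f$ holomorphic and $1$-periodic on the strip $|\mathrm{Im}\,x|<2^{-j}$, let $[f]_j$ be its supremum there. We call $f$ \emph{real} if it is real on $\R$.

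Let $V_l$, $l\ge0$, be the de la Vall\'ee Poussin operator. Its Fourier multiplier equals $1$ for $|k|\le2^{l-1}$, vanishes for $|k|\ge2^l$, and is affine in between. It is a convolution with a kernel of $L^1$ norm at most $3$. Put $\Delta_0=V_0$ and $\Delta_l=V_l-V_{l-1}$, so that $\Delta_lf$ has spectrum in $0<|k|<2^l$ for $l\ge1$. We take
\[
\|f\|_r=\sup_{l\ge0}2^{lr}|\Delta_lf|_0 .
\]
The space $\Lambda^r$ is an algebra and is stable under left composition with smooth maps. For a trigonometric polynomial $P$ of degree at most $2^l$, Bernstein's inequalities \cite{Z} give $[P']_j\le2\pi2^l[P]_j$ and $[P]_l\le e^{2\pi}|P|_0$.

Let $J=R_{1/4}$, so that $R_\theta=e^{2\pi\theta J}$. A holomorphic function $y$ on a strip is uniquely $y_1+iy_2$ with $y_1,y_2$ real, and $[y_1]_j,[y_2]_j\le[y]_j$. We set
\begin{equation}\label{S}
S(y)=\begin{pmatrix}y_1&y_2\\y_2&-y_1\end{pmatrix},\qquad\text{so that}\quad R_{-\phi}S(y)R_\phi=S(e^{-4\pi i\phi}y)\quad\text{for real }\phi .
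\end{equation}

\begin{lemma}\label{arith}
Let $\al$ be irrational.
\begin{enumerate}
\item[(a)] If $\rho\in\DC(\gamma,\tau)$, then $D_l\le2^{l\tau}/\gamma$. If $\Sigma_r<\infty$, then $\rho\in\DC(2^{-r}/\Sigma_r,r)$.
\item[(b)] For $\tau,r>1$, we have $|\T\setminus\DC(\gamma,\tau)|\le C(\tau)\gamma$ and $|\{\rho:\Sigma_r(\al,\rho)>T\}|\le C(r)/T$.
\item[(c)] If $r\le1$, then $\Sigma_r(\al,\rho)=\infty$ for every $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definitions. The first bound in (b) is a sum over $k$, and the second follows from it and (a) with $\tau=(1+r)/2$. The points $k\al$, $1\le k\le q_n$, are $2/q_n$-dense in $\T$. Hence $2^{-l}D_l\ge1/4$ whenever $2^{l-1}<q_n\le2^l$, which gives (c).
\end{proof}

\section{The inductive step}\label{s2}

In Sections \ref{s2}--\ref{s4} we fix $r>1$ and $(\al,\rho)$ with $\Sigma:=\Sigma_r(\al,\rho)<\infty$, and we regard $\rho$ as a real number. The constants $C,C_1$ depend only on $r$. Put
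\[
\Psi_j=\sum_{l\ge j}2^{-(r+1)(l-j)}D_l .
\]
Then $\Psi_j\ge2$ and $\Sigma\ge2$. Exchanging the sums, and using $D_l\le\Sigma2^{lr}$, we get
\begin{equation}\label{psi}
\sum_{j\ge0}2^{-jr}\Psi_j\le2\Sigma,\qquad\qquad \Psi_j\le2\gamma^{-1}2^{j\tau}\quad\text{if }\rho\in\DC(\gamma,\tau),\ \tau\le r .
\end{equation}

\begin{definition}
A real function $\phi$ with $[\phi]_j<\infty$ is \emph{$(\mu,j)$-admissible} if $\hat\phi(0)=\rho$ and $[\Delta_l\phi]_j\le\mu\Sigma^{-1}2^{-lr}$ for all $l\ge1$.
\end{definition}

\begin{proposition}\label{p1}
Let $0<\eta<1$. There are $\mu=\mu(r,\eta)\in(0,1)$ and a sequence $\eta_j\le\eta$ tending to $0$ such that the following holds for every $j\ge0$. Let $\phi$ be $(\mu,j)$-admissible, and let $X$ be real and traceless with $\Psi_j[X]_j\le\mu$. Then there are a real traceless $Y$ and a real function $\zeta$ with $[Y]_{j+1}\le C\Psi_j[X]_j$, $[\zeta]_j\le C[X]_j$, and
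\[
\bigl[e^{Y(\cdot+\al)}R_\phi e^Xe^{-Y}-R_{\phi+\zeta}\bigr]_{j+1}\le C\bigl(\eta_j+\Psi_j[X]_j\bigr)[X]_j .
\]
\end{proposition}

The sequence $(\eta_j)$ may depend on $(\al,\rho)$, but $\mu$ does not.

\begin{proof}[Proof of Theorem \ref{t1}]
By \eqref{lip}, $\|A-R_\rho\|_r\le C\ep$. Let $\delta_j=\sum_{l>j}|\Delta_lA|_0\le C\ep2^{-jr}$. Bernstein's inequality gives $[V_jA-R_\rho]_j\le C\ep$. So, for small $c$, the maps $A_j=V_jA/\sqrt{\det V_jA}$ are real, have determinant $1$, and satisfy
\begin{equation}\label{approx}
[A_{j+1}-A_j]_{j+1}+|A-A_{j+1}|_0\le C\delta_j .
\end{equation}
We construct real maps such that
\begin{equation}\label{ind}
B_j(\cdot+\al)A_jB_j^{-1}=R_{\phi_j}e^{X_j},\qquad \ep_j:=[X_j]_j\le M\ep2^{-jr},
\end{equation}
where $B_j=e^{Y_{j-1}}\cdots e^{Y_0}$, $\phi_j=\rho+z_0+\dots+z_{j-1}$, and
\begin{equation}\label{incr}
\hat z_i(0)=0,\qquad[z_i]_i\le C\ep_i,\qquad[Y_i]_{i+1}\le C\Psi_i\ep_i .
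\end{equation}
The constants $\eta$, $M$, $c$ will be chosen in this order, depending only on $r$. For $j=0$, \eqref{ind} holds with $\ep_0\le C\ep$.

Assume the construction is done up to step $j$. By \eqref{psi}, $\sum_{i\le j}\Psi_i\ep_i\le2Mc$. By Lemma \ref{smooth}(b), $\phi_j$ is $(CMc,j)$-admissible. For small $c$ we can therefore apply Proposition \ref{p1}, which gives $Y_j$ and $\zeta$, and we have $[B_{j+1}-I]_{j+1}\le1/2$. Set
\[
\omega_j=(\eta_j+\Psi_j\ep_j)\ep_j+\delta_j .
\]
With \eqref{approx} we obtain
\[
\bigl[B_{j+1}(\cdot+\al)A_{j+1}B_{j+1}^{-1}-R_{\phi_j+\zeta}\bigr]_{j+1}+\bigl|B_{j+1}(\cdot+\al)AB_{j+1}^{-1}-R_{\phi_j+\zeta}\bigr|_0\le C\omega_j .
\]
The cocycle in the second term has rotation number $\rho$, and $\hat\phi_j(0)=\rho$. Since $\zeta$ is small, \eqref{lip} gives $|\hat\zeta(0)|\le C\omega_j$. Put $z_j=\zeta-\hat\zeta(0)$. The identity in \eqref{ind} then holds at step $j+1$, with
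\begin{equation}\label{rec}
\ep_{j+1}\le C_1\bigl((\eta_j+\Psi_j\ep_j)\ep_j+\delta_j\bigr).
\end{equation}
Choose $\eta$ with $3C_1\eta\le2^{-r}$. Choose $M$ with $\ep_0\le M\ep$ and $3C_1\delta_j\le M\ep2^{-(j+1)r}$ for all $j$. Finally choose $c$ small enough for the preceding steps and with $6C_1Mc\le2^{-r}$. Then $\ep_{j+1}\le M\ep2^{-(j+1)r}$, which closes the induction.

By \eqref{psi} and \eqref{incr}, $B_j$ and $\phi_j$ converge uniformly on $\T$ to a solution of \eqref{conj} with $|B-I|_0\le C\ep\Sigma$. Since $[B_{j+1}-B_j]_{j+1}\le C\Psi_j\ep_j$, Lemma \ref{smooth}(b) and \eqref{psi} give (i). The same lemma gives $\|\phi-\rho\|_r\le C\ep$.

Suppose now that $A\in\Lambda^s$, so that $\delta_j=O(2^{-js})$. Both $\eta_j$ and $\Psi_j\ep_j$ tend to $0$. Hence \eqref{rec} reads $\ep_{j+1}\le o(1)\ep_j+O(2^{-js})$, and $\ep_j=O(2^{-js})$. Part (ii) follows as before. Here we may assume $\tau\le r$, because $\rho\in\DC(\gamma',r)$ for some $\gamma'>0$ by Lemma \ref{arith}(a).
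\end{proof}

\section{The twisted cohomological equation}\label{s3}

\begin{proposition}\label{p2}
Let $0<\eta<1$. There are $\mu=\mu(r,\eta)\in(0,1)$ and a sequence $\eta_j\le\eta$ tending to $0$ such that, if $\phi$ is $(\mu,j)$-admissible and $[f]_j<\infty$, there is $y$ with
\[
[y]_{j+1}\le C\Psi_j[f]_j,\qquad\bigl[e^{-4\pi i\phi}y(\cdot+\al)-y-f\bigr]_{j+1}\le\eta_j[f]_j .
\]
\end{proposition}

The proof rests on the following splitting of $\phi$.

\begin{lemma}\label{split}
There is a positive nonincreasing sequence $\kappa_n\to0$, with $\kappa_0\le C$, such that for all $\mu,j,n$, every $(\mu,j)$-admissible $\phi$ can be written
\[
\phi=\rho+g(\cdot+\al)-g+\psi,\qquad[g']_j\le\mu\kappa_n2^n,\qquad[\psi]_j\le\mu\kappa_n/D_n ,
\]
where $g$ is a real trigonometric polynomial.
\end{lemma}

\begin{proof}
Let $m=m(n)\le n$ be the least index with $D_m>D_n/2$. Since $D_n\to\infty$, the nondecreasing sequence $m(n)$ tends to infinity. Put $\psi=\sum_{l\ge\max(m,1)}\Delta_l\phi$. Then
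\[
D_n[\psi]_j\le C\mu\Sigma^{-1}2^{-mr}D_m\le C\mu\Sigma^{-1}b_n,\qquad b_n:=\sup_{l\ge m(n)}2^{-lr}D_l .
\]
The sequence $b_n\le\Sigma$ is nonincreasing and tends to $0$.

Let $\Omega_l=\max_{1\le q\le2^l}\dt{q\al}^{-1}$. We claim that
\begin{equation}\label{omega}
\Omega_l\le2^{n+2}\sum_{i\le l}2^{-i}D_i\qquad\text{for }l<m .
\end{equation}
Let $2^{i-1}<q\le2^i$ with $0\le i\le l$. Choose $|k|\le2^n$ with $\dt{2\rho-k\al}=1/D_n$, and write $k=k_0+bq$ with $|k_0|<q$ and $|b|\le2^n/q$. Since $D_i\le D_n/2$,
\[
\frac1{D_i}\le\dt{2\rho-k_0\al}\le\frac1{D_n}+\frac{2^n}q\dt{q\al}\le\frac1{2D_i}+2^{n-i+1}\dt{q\al}.
\]
This proves \eqref{omega}.

For $1\le l<m$, Lemma \ref{bohr} gives a real trigonometric polynomial $g_l$, of degree less than $2^l$, with $g_l(\cdot+\al)-g_l=\Delta_l\phi$ and $[g_l]_j\le C\Omega_l[\Delta_l\phi]_j$. Let $g=\sum_{1\le l<m}g_l$. By Bernstein's inequality and \eqref{omega},
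\[
2^{-n}[g']_j\le C\mu\Sigma^{-1}a_n,\qquad a_n:=\sum_{l\ge1}2^{l(1-r)}\min\Bigl(2^{-n}\Omega_l,\ 4\sum_{i\le l}2^{-i}D_i\Bigr).
\]
Since $r>1$, we have $\sum_l2^{l(1-r)}\sum_{i\le l}2^{-i}D_i\le C\Sigma$. Thus $a_n\le C\Sigma$, and $a_n$ decreases to $0$ by dominated convergence. Take $\kappa_n=C(a_n+b_n)/\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Fix an integer $K\ge1$ and assume $\mu2^K\kappa_0\le1$. Put
\[
K_j=K+\lfloor\log_2(\kappa_0/\kappa_j)\rfloor,\qquad n=j+K_j ,
\]
and apply Lemma \ref{split} with this $n$. Since $g$ is real,
\[
\sup_{|\mathrm{Im}\,x|<2^{-j}}|\mathrm{Im}\,g(x)|\le2^{-j}[g']_j\le\mu2^{K_j}\kappa_j\le1 .
\]
Hence $[e^{\pm4\pi ig}]_j\le C$. Also $[\psi]_j\le1$.

Let $\mathcal Lw=e^{-4\pi i\rho}w(\cdot+\al)-w$. By Lemma \ref{bohr}, $[\mathcal L^{-1}P]_i\le CD_l[P]_i$ for every $i$ and every trigonometric polynomial $P$ of degree at most $2^l$. Define
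\[
F=e^{-4\pi ig}f,\qquad w=\mathcal L^{-1}V_nF,\qquad y=e^{4\pi ig}w .
\]
Write $V_nF=V_jF+\sum_{j<l\le n}\Delta_lF$ and use Lemma \ref{smooth}(a) with exponent $r+1$. This gives $[w]_{j+1}\le C\Psi_j[f]_j$, which is the bound on $y$. Next,
\[
e^{-4\pi i\phi}y(\cdot+\al)-y-f=e^{4\pi ig}\Bigl((e^{-4\pi i\psi}-1)e^{-4\pi i\rho}w(\cdot+\al)+V_nF-F\Bigr).
\]
We have $[w]_j\le CD_n[f]_j$, $[\psi]_j\le\mu\kappa_j/D_n$, and $[V_nF-F]_{j+1}\le C2^{-K_j}[f]_j$. So the error is at most $\eta_j[f]_j$, where $\eta_j=C(\mu\kappa_j+2^{-K_j})\to0$. Since $K_j\ge K$ and $\kappa_j\le C$, we get $\eta_j\le\eta$ by taking $K$ large and then $\mu$ small, in terms of $r$ and $\eta$ only.
\end{proof}

\section{Proof of Proposition \ref{p1}}\label{s4}

Write $X=2\pi\zeta J+S(f)$ with $\zeta$ real. Then $[\zeta]_j+[f]_j\le C[X]_j$. Let $y$ be given by Proposition \ref{p2} for the right-hand side $-f$, and put
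\[
Y=S(y),\qquad W=R_{-\phi}Y(\cdot+\al)R_\phi-Y .
\]
By \eqref{S},
\[
[Y]_{j+1}\le C\Psi_j[X]_j,\qquad[W+S(f)]_{j+1}\le C\eta_j[X]_j,\qquad[W]_{j+1}\le C[X]_j ,
\]
and $e^{Y(\cdot+\al)}R_\phi e^Xe^{-Y}=R_\phi\,e^{Y+W}e^Xe^{-Y}$.

The analytic map $(Y,W,X)\mapsto e^{Y+W}e^Xe^{-Y}$ equals $I$ when $W=X=0$, whatever $Y$ is. Its differential at the origin is $W+X$. Hence, for bounded arguments,
\[
e^{Y+W}e^Xe^{-Y}=I+W+X+O\bigl((\|W\|+\|X\|)(\|Y\|+\|W\|+\|X\|)\bigr).
\]
In particular there is no term of order $\|Y\|^2$. Finally,
\[
I+W+X=R_\zeta+O(\eta_j[X]_j+[X]_j^2),
\]
and $[R_\phi]_j\le C$ by admissibility. Since $\Psi_j\ge2$, the proposition follows. \qed

\section{Counterexamples: proof of Theorem \ref{t2}}\label{s5}

Let $H_k=S(e^{2\pi ikx})=R_{kx/2}\,\mathrm{diag}(1,-1)\,R_{-kx/2}$. Suppose first that $2\rho=k\al$ modulo $1$. Then
\[
R_\rho e^{tH_k(x)}=\pm R_{k(x+\al)/2}\,\mathrm{diag}(e^t,e^{-t})\,R_{-kx/2}.
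\]
For small $t>0$ this cocycle is close to $R_\rho$, has rotation number $\rho$, and has iterates of norm $e^{nt}$. So we assume from now on that $2\rho\notin\Z\al+\Z$.

Let $G$ range over the entire $1$-periodic maps that are $\SL$-valued on $\R$ and homotopic to the identity, and put $A_G=G(\cdot+\al)R_\rho G^{-1}$. Let $\mathcal X$ be the closure of the set of all $A_G$ in the topology under consideration. It is a complete metric space containing $R_\rho$, and all its elements have rotation number $\rho$. We show that a generic element of $\mathcal X$ has the required property.

Let $|k|\le2^l$, $0\le t\le T$ and $\tilde G=Ge^{tH_k}$. By \eqref{S}, $[R_{-\rho}H_k(\cdot+\al)R_\rho-H_k]_l\le C\dt{2\rho-k\al}$. Hence
\begin{equation}\label{ak}
[\tilde G]_l\le e^{Ct}[G]_l,\qquad[A_{\tilde G}-A_G]_l\le C(T)\,[G]_l^2\,t\,\dt{2\rho-k\al}.
\end{equation}

\begin{lemma}\label{big}
We have $\sup_{n\ge0}|A_G^{(n)}|_0\ge\frac12\|G(0)\|^2$.
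\end{lemma}

\begin{proof}
The closure of $\{(n\al,2n\rho):n\ge0\}$ is a subgroup of $\T^2$ that projects onto the first factor. If it met $\{0\}\times\T$ only at $0$, it would be the graph of some $x\mapsto kx$, and then $2\rho=k\al$. So it contains a point $(0,\theta)$ with $\dt\theta\ge1/3$. One of the matrices $\pm G(0)R_{\theta/2}G(0)^{-1}$ is thus a limit of the $A_G^{(n)}(0)$. Its norm is at least $|\sin\pi\theta|\,\|G(0)\|^2$.
\end{proof}

\head{Proof of (i) and (ii).} The sets $\{A\in\mathcal X:\sup_n|A^{(n)}|_0\le N\}$ are closed, and by Baire's theorem it suffices to show that they have empty interior. By Lemma \ref{big}, it is enough to approximate a given $A_G$, for a given $T>0$, by cocycles $A_{\tilde G}$ with $\tilde G(0)=G(0)\,\mathrm{diag}(e^T,e^{-T})$.

In case (i), choose $|k_l|\le2^l$ with $\dt{2\rho-k_l\al}=1/D_l$. For large $n$ put
\[
\lambda=T\Big/\sum_{l\le n}2^{-lr}D_l,\qquad t_l=\lambda2^{-lr}D_l,\qquad G_{-1}=G,\quad G_l=G_{l-1}e^{t_lH_{k_l}}\quad(0\le l\le n).
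\]
Since $\sum t_l=T$, the map $\tilde G=G_n$ has the required value at $0$. By \eqref{ak}, $[G_l]_l\le e^{CT}[G]_0$ and $[A_{G_l}-A_{G_{l-1}}]_l\le C(G,T)\lambda2^{-lr}$. Lemma \ref{smooth}(b) gives $\|A_{\tilde G}-A_G\|_r\le C(G,T,r)\lambda$. This tends to $0$ as $n\to\infty$, because $\Sigma_r=\infty$.

In case (ii), take $\tilde G=Ge^{TH_k}$. By \eqref{ak} and Cauchy's estimates, the $C^m$ norm of $A_{\tilde G}-A_G$ is at most $C(G,T,m)\max(1,|k|)^m\dt{2\rho-k\al}$. For each integer $m\le p$ this can be made arbitrarily small.

\head{Proof of (iii).} If $B$ solves \eqref{conj}, then $P=(B^TB)^{-1}$ satisfies
\begin{equation}\label{form}
P=P^T>0,\qquad\det P=1,\qquad APA^T=P(\cdot+\al).
\end{equation}
For $A=A_G$, the only continuous solution of \eqref{form} is $GG^T$. Indeed, the traceless part $S(y)$ of $G^{-1}P(G^T)^{-1}$ satisfies $y(\cdot+\al)=e^{4\pi i\rho}y$, which forces $y=0$.

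Fix $s>s'>r-\tau$. By Ascoli's theorem, the set of $A\in\mathcal X$ for which \eqref{form} has a solution with $\|P\|_s\le N$ is closed. Given $G$, take $\tilde G=Ge^{tH_k}$ with $t=|k|^{-s'}$, where $|k|\to\infty$ and $\dt{2\rho-k\al}=O(|k|^{-\tau})$. By \eqref{ak} and Lemma \ref{smooth}(b),
\[
\|A_{\tilde G}-A_G\|_r=O(|k|^{r-\tau-s'})\to0 .
\]
On the other hand $\tilde G\tilde G^T=G(\cosh(2t)I+\sinh(2t)H_k)G^T$ has $\Lambda^s$ norm at least $c(G,s)\,t|k|^s\to\infty$. So our closed set has empty interior. Apply Baire's theorem, with $N\to\infty$ and $s\downarrow r-\tau$ along a sequence. \qed

\section{Schr\"odinger cocycles: proof of Theorem \ref{t3}}\label{s6}

A cocycle is \emph{$L^2$-conjugate to rotations} if $U(x+\al)^{-1}A(x)U(x)\in\SO$ almost everywhere, for some measurable $U:\T\to\SL$ with $\|U\|\in L^2$. Let $Z=\{E:L(E)=0\}$. The function $\rho(E)=\rho(\al,A_{v,E})\in[0,1/2]$ is continuous and monotone. We use two results, valid for continuous $v$ and irrational $\al$.
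\begin{itemize}
\item[(K1)] For every $x$, the absolutely continuous spectrum of $H_x$ is the essential closure of $Z$ (Ishii, Pastur and Kotani, see \cite{S}; Last and Simon \cite{LS}).
\item[(K2)] For almost every $E\in Z$, the cocycle $(\al,A_{v,E})$ is $L^2$-conjugate to rotations, and $\rho'(E)$ exists and is nonzero (\cite{S,DeS}; see \cite[Section 2]{AK1}).
\end{itemize}

\subsection{Small potentials}

Shifting $E$, we assume that $\|v\|_r$ is small. For $E\in[-1,1]$, the matrix $A_{0,E}$ is conjugate, by a uniformly bounded matrix, to $R_\theta$ with $E=2\cos2\pi\theta$ and $\theta\in[1/6,1/3]$. By \eqref{lip}, $\rho([-1,1])$ is an interval of length at least $1/10$.

Let $\tau=(1+r)/2$, and fix $\gamma=\gamma(r)$ so that $|\T\setminus\DC(\gamma,\tau)|<1/20$. Let $\mathcal E$ be the set of $E\in[-1,1]$ with $\rho(E)\in\DC(\gamma,\tau)$. For small $\ep_0(r)$, Theorem \ref{t1} applies at every $E\in\mathcal E$ and gives uniformly bounded conjugacies. By \eqref{lip}, $\rho$ is then Lipschitz on $\mathcal E$. Since $|\rho(\mathcal E)|\ge1/20$, we get $|\mathcal E|>0$. As $\mathcal E\subset Z$, (K1) completes the proof of (ii).

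\subsection{Renormalization}

By (K2), the set of $E\in Z$ for which $\rho(E)$ lies in a given null set is null. So (i) is a consequence of the following statement.

\begin{proposition}\label{p3}
For every irrational $\al$ there is a set $\mathcal P(\al)\subset\T$ of full measure with the following property. Let $r>1$, and let $A\in\Lambda^r$ be homotopic to the identity and $L^2$-conjugate to rotations, with $\rho(\al,A)\in\mathcal P(\al)$. Then \eqref{conj} has a solution with $B\in\Lambda^s$ for all $0<s<r-1$.
\end{proposition}

Take $0<\al<1$, and put $\beta_n=q_n\al-p_n$ and $\al_n=-\beta_n/\beta_{n-1}\in(0,1)$. Recall that
\[
q_n+\al_nq_{n-1}=1/|\beta_{n-1}|,\qquad\tfrac12\le q_n|\beta_{n-1}|\le1,\qquad\al_n\al_{n+1}\le\tfrac12 .
\]
For $\rho\in[0,1)$ and $\iota\in\{-1,0,1\}$, define
\[
\rho_{n,\iota}=\rho/|\beta_{n-1}|-(\lfloor q_{n-1}\rho\rfloor+\iota)\al_n\pmod 1 .
\]
Let $\mathcal P(\al)$ be the set of $\rho$ such that, for every $t>1$, the sequence $\max_\iota\Sigma_t(\al_n,\rho_{n,\iota})$ has finite terms and a finite lower limit.

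On each interval $[i/q_{n-1},(i+1)/q_{n-1})$, the map $\rho\mapsto\rho_{n,\iota}$ is affine and goes at least once around the circle. Taking preimages therefore at most doubles measures. By Lemma \ref{arith}(b) and Fatou's lemma, applied to a sequence $t\downarrow1$, the set $\mathcal P(\al)$ has full measure.

Now let $A$ be as in the proposition, and fix $1<r_0<r_1<\min(r,2)$. Choose the lift of $A$ whose rotation number $\rho$ lies in $[0,1)$. It determines lifts of all the iterates.

\begin{lemma}\label{ren}
After a constant conjugacy, there is $x_0$ such that the maps
\[
P_n(y)=A^{(q_{n-1})}(x_0+\beta_{n-1}y),\qquad Q_n(y)=A^{(q_n)}(x_0+\beta_{n-1}y)
\]
satisfy $P_n-R_{a_{n-1}}\to0$ and $Q_n-R_{a_n}\to0$ in $C^{r_0}$ on compact subsets of $\R$. Here $a_n\in\R$ is the image of the angle $0$ under the lift of $A^{(q_n)}(x_0)$.
\end{lemma}

\begin{proof}
Let $O=U(\cdot+\al)^{-1}AU$ and $u=\|U\|^2\in L^1$. Put
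\begin{equation}\label{gamma}
\Gamma_m=\frac1m(A^{(m)})^{-1}(A^{(m)})'=\frac1m\sum_{k<m}(A^{(k)})^{-1}\,\Gamma_1(\cdot+k\al)\,A^{(k)} .
\end{equation}
Apply Birkhoff's theorem to the map $(x,R)\mapsto(x+\al,O(x)R)$ of $\T\times\SO$ and the integrable function $R^{-1}(U^{-1}\Gamma_1U)(x)R$. It shows that $\Gamma_m$ converges almost everywhere to some $\Gamma$.

By the theorems of Egorov and Lusin, there is a compact set $\mathcal K$ of positive measure on which $U$ is continuous and $\Gamma_m\to\Gamma$ uniformly. We may assume that $O\in\SO$ along the orbits of all points of $\mathcal K$. Choose a density point $x_0\in\mathcal K$ with $\sup_m\frac1m\sum_{k<m}u(x_0+k\al)<\infty$. Conjugating by a constant, we assume $U(x_0)=I$. Then $\|A^{(k)}(x_0)\|^2=u(x_0+k\al)$.

Fix $K>0$, and let $|x-x_0|\le K/m$ and $k\le m$. In this proof, constants may depend on $A$, $x_0$ and $K$. The matrix $A^{(k)}(x_0)^{-1}A^{(k)}(x)$ is the product of the factors
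\[
I+A^{(i)}(x_0)^{-1}\bigl(A(x_0+i\al)^{-1}A(x+i\al)-I\bigr)A^{(i)}(x_0),\qquad0\le i<k .
\]
Their norms are at most $1+Cu(x_0+i\al)/m$. Hence $\|A^{(k)}(x)\|^2\le Cu(x_0+k\al)$, and $\|\Gamma_k(x)\|\le C$ by \eqref{gamma}. For a constant matrix $M$, the derivative of $(A^{(k)})^{-1}MA^{(k)}$ is its commutator with $k\Gamma_k$. So \eqref{gamma} also gives, for $x,x'$ within $K/m$ of $x_0$,
\begin{equation}\label{hold}
\|\Gamma_m(x)-\Gamma_m(x')\|\le C\bigl(m|x-x'|+|x-x'|^{r_1-1}\bigr)\le C(m|x-x'|)^{r_1-1}.
\end{equation}
Every such $x$ is within $o(1/m)$ of $\mathcal K$. Therefore $\Gamma_m(x)\to\Gamma(x_0)$ uniformly for $|x-x_0|\le K/m$.

From now on, $o(1)$ is uniform for $y$ in compact sets. We have
\begin{equation}\label{logder}
P_n^{-1}P_n'=q_{n-1}\beta_{n-1}\Gamma(x_0)+o(1),\qquad Q_n^{-1}Q_n'=q_n\beta_{n-1}\Gamma(x_0)+o(1).
\end{equation}
Since $x_0$ is a density point, each $y$ is within $o(1)$ of some $y'$ such that $x'=x_0+\beta_{n-1}y'$, $x'+\beta_{n-1}$ and $x'+\beta_n$ all lie in $\mathcal K$. At these three points $U=I+o(1)$. So $P_n(y')$ and $Q_n(y')$ are within $o(1)$ of $\SO$, and by \eqref{logder} so are $P_n(y)$ and $Q_n(y)$. As $q_n|\beta_{n-1}|\ge1/2$, it follows from \eqref{logder} that $\Gamma(x_0)=2\pi\vartheta J$ for some $\vartheta\in\R$.

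The lifts of $P_n(y)$ and $Q_n(y)$ are thus, up to $o(1)$, the translations by $a_{n-1}+\vartheta q_{n-1}\beta_{n-1}y$ and $a_n+\vartheta q_n\beta_{n-1}y$. The identity
\begin{equation}\label{comm}
Q_n(y+1)P_n(y)=P_n(y-\al_n)Q_n(y)
\end{equation}
holds for the lifts too, since both sides are the same iterate of $A$. At $y=0$ it gives $\vartheta\beta_{n-1}(q_n+\al_nq_{n-1})=o(1)$, that is, $\vartheta=0$. So the logarithmic derivatives in \eqref{logder} tend to $0$. They are bounded in $C^{r_1-1}$ by \eqref{hold}, and interpolation concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
\emph{Normalization.} Let $i_n=\lfloor a_{n-1}\rfloor$, $b_n=a_{n-1}-i_n$, and $\tilde P_n(y)=R_{-b_n(y+1)}P_n(y)R_{b_ny}$. Then $\tilde P_n\to I$ in $C^{r_0}$ on compact sets. Let $\chi$ be smooth, with $\chi=0$ for $y\le1/3$ and $\chi=1$ for $y\ge2/3$. For large $n$, define
\[
M_n(y)=\exp\bigl(-\chi(y)\log\tilde P_n(y-1)\bigr),\qquad-\tfrac13<y<\tfrac43 .
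\]
The relation $M_n(y+1)\tilde P_n(y)=M_n(y)$ holds for $|y|<1/3$, and we use it to extend $M_n$ to $\R$. The map $N_n(y)=M_n(y)R_{-b_ny}$ is locally in $\Lambda^r$ and satisfies $N_n(y+1)P_n(y)N_n(y)^{-1}=I$. By \eqref{comm},
\[
\hat A_n(y)=N_n(y-\al_n)Q_n(y)N_n(y)^{-1}
\]
is $1$-periodic. It belongs to $\Lambda^r$, and $\|\hat A_n-R_{a_n+b_n\al_n}\|_{r_0}\to0$.

\emph{The rotation number of $(-\al_n,\hat A_n)$.} Lift $N_n$ continuously so that, on compact sets, it is close to the translation by $-b_ny$. In the new coordinates, the lift of $P_n$ is the translation by an integer close to $a_{n-1}-b_n$, hence by $i_n$. The lift of $Q_n$ becomes a lift of $\hat A_n$, whose rotation number is
\begin{equation}\label{rho1}
\hat\rho_n=a_n+b_n\al_n+o(1).
\end{equation}
Fix $n$, let $k\to\infty$ and $l=\lfloor k\al_n\rfloor$, and consider the lift of $A^{(kq_n+lq_{n-1})}(x_0)$. It displaces angles by $(kq_n+lq_{n-1})\rho+o(k)$. It moves the base point from $y=0$ to $y=l-k\al_n\in(-1,0]$, so the change of coordinates alters the displacement by a bounded amount. In the new coordinates the displacement is $k\hat\rho_n+li_n+o(k)$. Hence
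\begin{equation}\label{rho2}
\hat\rho_n+i_n\al_n=(q_n+\al_nq_{n-1})\rho=\rho/|\beta_{n-1}| .
\end{equation}
By \eqref{rho1} and \eqref{rho2}, the numbers $\xi_n=a_n-q_n\rho$ satisfy $\xi_n=-\al_n\xi_{n-1}+o(1)$. Since $\al_n\al_{n+1}\le1/2$, we get $\xi_n\to0$. So, for large $n$, $|i_n-\lfloor q_{n-1}\rho\rfloor|\le1$, and $\hat\rho_n$ is one of the $\rho_{n,\iota}$ modulo $1$.

\emph{Conclusion.} The series $\Sigma_t$ does not change when the frequency changes sign. As $\rho\in\mathcal P(\al)$, there is a large $n$ for which Theorem \ref{t1}, with exponent $r_0$, applies to $(-\al_n,\hat A_n)$. Moreover $\Sigma_t(\al_n,\hat\rho_n)<\infty$ for all $t>1$. By Lemma \ref{arith}(a) and Theorem \ref{t1}(ii), the conjugacy $\hat B$ lies in $\Lambda^s$ for all $0<s<r-1$.

Define $\tilde B(x_0+\beta_{n-1}y)=\hat B(y)N_n(y)$. The field of positive matrices $P=(\tilde B^T\tilde B)^{-1}$ on $\R$ is invariant, in the sense of \eqref{form}, under $(\beta_{n-1},A^{(q_{n-1})})$ and $(\beta_n,A^{(q_n)})$. Since $p_nq_{n-1}-p_{n-1}q_n=\pm1$, these two maps of $\R\times\R^2$ generate the same group as $(1,I)$ and $(\al,A)$. So $P$ is $1$-periodic and satisfies \eqref{form}, and $B=P^{-1/2}$ solves \eqref{conj}.
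\end{proof}

\section{Potentials of class $C^1$: proof of Theorem \ref{t4}}\label{s7}

In this section $\al$ may be rational. Put $L(E)=\lim\frac1n\int\log\|A_{v,E}^{(n)}(x)\|\,dx$ and $Z(\al,v)=\{L=0\}$. Let $\nu$ be the density of states, that is, the spectral measure of $(H_x,\delta_0)$ averaged over $x$. Its moments are continuous in $(\al,v)\in\T\times C^0$, so $\nu$ is weakly continuous. The Thouless formula reads $L(E)=\int\log|E-E'|\,d\nu(E')$. The next lemma is the semicontinuity of \cite{AD}, with the frequency allowed to vary.

\begin{lemma}\label{usc}
If $(\al',v')\to(\al,v)$ in $\T\times C^0$, then $|Z(\al',v')\setminus Z(\al,v)|\to0$.
\end{lemma}

\begin{proof}
The map $E'\mapsto\log|\cdot-E'|$ is continuous into $L^1_{\rm loc}$. So the exponent of $(\al',v')$ tends to $L$ in $L^1_{\rm loc}$. The sets $Z(\al',v')$ lie in a fixed interval, and therefore $\int_{Z(\al',v')}L\to0$. As $L>0$ off $Z(\al,v)$, the lemma follows.
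\end{proof}

We recall some Floquet theory \cite{DF}. The spectrum of the operator with $q$-periodic potential $V\in\R^q$ consists of consecutive bands $\sigma_1(V),\dots,\sigma_q(V)$. Their endpoints are nondecreasing and $1$-Lipschitz functions of $V$, for the supremum norm. The integrated density of states $N_V$ increases from $(k-1)/q$ to $k/q$ on $\sigma_k(V)$. For $E$ interior to a band, let $u$ be a Bloch solution with $|\mathrm{Im}(\bar u_nu_{n+1})|=1$. Then
\[
\partial N_V(E)/\partial V_n=-\frac1{\pi q}\,\mathrm{Im}\,\langle\delta_n,(H-E-i0)^{-1}\delta_n\rangle=-\frac{|u_n|^2}{2\pi q}.
\]
Since $|u_n|^2+|u_{n+1}|^2\ge2$, we get, for $W\in[0,1]^q$ and with indices modulo $q$,
\begin{equation}\label{speed}
-\frac d{ds}\Big|_{s=0}N_{V+sW}(E)\ge\frac1{2\pi q}\sum_{n=1}^q\min(W_n,W_{n+1})\ge\frac1{2\pi}\Bigl(\frac2q\sum_{n=1}^qW_n-1\Bigr).
\end{equation}
Taking $W\equiv1$ shows that $N_V'\ge1/2\pi$ on the bands, which thus have length at most $2\pi/q$.

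For $\al=p/q$, the exponent $L$ is the average of the exponents of the periodic operators $H_x$, and these are continuous in $x$. Hence $Z$ is the intersection of the spectra of all the $H_x$. It is compact, and
\begin{equation}\label{leb}
|K|\le2\pi\nu(K)\qquad\text{for every compact }K\subset Z .
\end{equation}

\subsection{One perturbation}

\begin{lemma}\label{one}
Let $\al\in\T$, let $v$ and $w$ be smooth with $0\le w\le1$ and $\int w\ge3/4$, let $0<a\le1$, and let $K\subset\R$ be compact. Let $p/q\to\al$ be reduced fractions with $q\to\infty$. There are signs, and smooth functions $\zeta_q\to0$ in $C^1$, such that the potentials
\[
v_q=v+\zeta_q\pm\frac a{2\pi q}\,w(x)\sin2\pi qx
\]
satisfy $\limsup\nu_q(K\cap Z(p/q,v_q))\le(1-c_0a)\nu(K)$. Here $\nu_q$ and $\nu$ are the densities of states of $(p/q,v_q)$ and $(\al,v)$, and $c_0=1/(12\pi^3)$.
\end{lemma}

\begin{proof}
Let $t(x)=\frac a{2\pi q}\sin2\pi qx$ and $v^\pm=v+\zeta_q\pm tw$. Let $V^\pm(x),W(x)\in\R^q$ be the values of $v^\pm,w$ along the orbit $x+np/q$. As $t$ is constant along orbits,
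\[
V^+(x)-V^-(x)=2t(x)W(x).
\]
By Lemma \ref{gaps} we can choose $\zeta_q$, as small as we like, so that the bands of $V^\pm(x)$ are disjoint for all $x$ and both signs. Since $\T$ is connected, $Z^\pm=Z(p/q,v^\pm)$ is then the union of the intervals $I_k^\pm=\bigcap_x\sigma_k(V^\pm(x))$, some of which may be empty. The corresponding densities of states $\nu^\pm$ have no atoms, and $\nu^\pm(I_k^\pm)\le1/q$. We claim that, for large $q$ and every $k$,
\begin{equation}\label{loss}
\nu^+(I_k^+)+\nu^-(I_k^-)\le(2-2c_0a)/q .
\end{equation}

This is clear if one of the two intervals has empty interior. Otherwise let $E^\pm$ be their left endpoints. Assume $E^+\ge E^-$; the other case is symmetric, with $t>0$ in place of $t<0$. Let $E$ be interior to $I_k^+$, and let $x$ satisfy $t(x)<0$, so that $V^+(x)\le V^-(x)$. Along the segment from $V^-(x)$ to $V^+(x)$, the left end of the $k$-th band is at most $E^-<E$. Its right end is at least that of $\sigma_k(V^+(x))$, which exceeds $E$. So \eqref{speed} applies along the whole segment. For large $q$ its right-hand side is at least $1/6\pi$, uniformly in $x$. Hence
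\[
N_{V^+(x)}(E)\ge N_{V^-(x)}(E)+\frac{|t(x)|}{3\pi}\ge\frac{k-1}q+\frac{|t(x)|}{3\pi}.
\]
For all other $x$ we have $N_{V^+(x)}(E)\ge(k-1)/q$. Since $\int_{\{t<0\}}|t|=a/(2\pi^2q)$, averaging over $x$ gives
\[
\frac{k-1+2c_0a}q\le\nu^+\bigl((-\infty,E]\bigr)\le\frac kq
\]
on the interior of $I_k^+$. This proves \eqref{loss}.

Let $\mathcal I$ be the set of $k$ such that $I_k^+$ or $I_k^-$ meets $K$. For $k\in\mathcal I$ and every $x$, the band $\sigma_k(V^+(x))$ lies in the $10/q$-neighborhood of $K$. So $\#\mathcal I/q$ is at most the $\nu^+$ measure of this neighborhood. As $\nu^+\to\nu$ weakly and $K$ is compact, $\#\mathcal I/q\le\nu(K)+o(1)$. Sum \eqref{loss} over $\mathcal I$ and choose the better sign.
\end{proof}

\subsection{Accumulating the perturbations}

By Lemma \ref{usc}, the set of $(\al,v)\in\T\times C^1$ with $|Z(\al,v)|<\theta$ is open for each $\theta>0$. We show that it is dense. The theorem then follows from Baire's theorem and (K1), since a generic $\al$ is irrational.

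Let $(\al_0,v_0)$ be given, with $v_0$ smooth. Let $0<a<\delta<1$, $n=\lfloor\delta^2/(20a^2)\rfloor\ge1$ and $\eta>0$. Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $[-1/2,1/2]$ and to $0$ outside $(-1,1)$. We construct pairs $(\al_i,v_i)$, $1\le i\le n$, with $\al_i$ rational and $v_i$ smooth. Write $Z_i$ and $\nu_i$ for their zero sets and densities of states, and put
\[
g_i=(v_i-v_0)',\qquad K_0=\overline{Z_0},\qquad K_{i+1}=K_i\cap Z_{i+1}.
\]
We require
\begin{equation}\label{mart}
|g_i|_0<3\delta,\qquad\int g_i^2\le ia^2 .
\end{equation}

Given $(\al_i,v_i)$ with $i<n$, put $w=\chi(g_i/\delta)$. By \eqref{mart} and Chebyshev's inequality, $\int w\ge1-4ia^2/\delta^2\ge3/4$. Let $(\al_{i+1},v_{i+1})$ be given by Lemma \ref{one}, with $K=K_i$ and $q$ large. Then, uniformly as $q\to\infty$,
\[
g_{i+1}=g_i\pm aw\cos2\pi qx+o(1).
\]
Because $w$ vanishes where $|g_i|\ge\delta$, the first bound in \eqref{mart} persists. The second persists by the Riemann--Lebesgue lemma. By Lemmas \ref{usc} and \ref{one}, for large $q$ we also have
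\[
|\al_{i+1}-\al_i|+|v_{i+1}-v_i|_0\le\eta,\qquad|Z_{i+1}\setminus Z_i|\le\eta,\qquad\nu_{i+1}(K_{i+1})\le(1-c_0a)\nu_i(K_i)+\eta .
\]

The set $Z_n\setminus K_n$ is contained in the union of the sets $Z_{i+1}\setminus Z_i$, $0\le i<n$. So \eqref{leb} gives
\[
|Z_n|\le2\pi\bigl((1-c_0a)^n+n\eta\bigr)+n\eta .
\]
For fixed $\delta$ we have $na\to\infty$ as $a\to0$. Choosing $a$ and then $\eta$ small, we get $|Z_n|<\theta$, with $(\al_n,v_n)$ within $4\delta$ of $(\al_0,v_0)$ in $\T\times C^1$. \qed

\section{Appendix}

\begin{lemma}\label{smooth}
\begin{enumerate}
\item[(a)] For $m>0$ and $j,l\ge0$,
\[
[f-V_lf]_{j+1}+[\Delta_lf]_{j+1}\le C(m)\min(1,2^{-m(l-j)})[f]_j .
\]
\item[(b)] Let $r>0$ and $[f_i]_i\le K2^{-ir}$ for $i\ge0$. Then $[\Delta_l\sum_{i<j}f_i]_j\le C(r)K2^{-lr}$ for all $j,l$, and $\|\sum_if_i\|_r\le C(r)K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we may take $m$ to be an integer. The operator $V_l$ has norm at most $3$ on each horizontal line and fixes the polynomials of degree at most $2^{l-1}$. By Jackson's theorem \cite{Z}, $[f-V_lf]_{j+1}\le C(m)2^{-lm}[f^{(m)}]_{j+1}$, and Cauchy's estimate gives (a). For (b), sum (a) over $i$ with $m=r+1$.
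\end{proof}

The next lemma is a form of Bohr's inequality.

\begin{lemma}\label{bohr}
Let $\theta\in\R$, and let $P$ be a trigonometric polynomial such that $\dt{k\al-\theta}\ge d>0$ for all $k$ in its spectrum. The unique solution of $e^{-2\pi i\theta}w(\cdot+\al)-w=P$ with the same spectrum satisfies $|w|_0\le Cd^{-1}|P|_0$ and $[w]_j\le Cd^{-1}[P]_j$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $h$ be the function on $\T$ equal to $1/(e^{2\pi it}-1)$ for $\dt t\ge d$, and affine on $[-d,d]$. Then $\|h\|_{L^2}\le Cd^{-1/2}$ and $\|h'\|_{L^2}\le Cd^{-3/2}$. The Cauchy--Schwarz inequality, applied separately to $|n|\le1/d$ and $|n|>1/d$, gives $\sum|\hat h(n)|\le C/d$. Comparing Fourier coefficients, we find
\[
w(x)=\sum_n\hat h(n)e^{-2\pi in\theta}P(x+n\al).\qedhere
\]
\end{proof}

\begin{lemma}\label{gaps}
Let $p/q$ be reduced, with $q\ge3$, and let $v$ be smooth. For almost every real trigonometric polynomial $\zeta$ of degree at most $q$, the $q$ bands of the potential $\bigl((v+\zeta)(x+np/q)\bigr)_n$ are disjoint for every $x$.
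\end{lemma}

\begin{proof}
If two bands of $V$ touch at $E$, the transfer matrix over a period is $\pm I$. Three consecutive steps, with $E-V_n$ equal to $a,b,c$, have product
\[
\begin{pmatrix}abc-a-c&1-bc\\ab-1&-b\end{pmatrix},
\]
which determines $(a,b,c)$ if $b\ne0$. So either $E-V$ vanishes identically, or three of its entries are determined by the others and the sign. The potentials with two touching bands thus form a semialgebraic subset of $\R^q$ of dimension at most $q-2$.

The map $(x,\zeta)\mapsto((v+\zeta)(x+np/q))_n$ is a submersion. The preimage of this subset is therefore a finite union of submanifolds of codimension at least $2$. Its projection to the space of $\zeta$ has measure zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} F. Argentieri, B. Fayad, \emph{Reducibility without KAM}, arXiv:2305.16977.
\bibitem{A} A. Avila, \emph{On the Kotani--Last and Schr\"odinger conjectures}, J. Amer. Math. Soc. 28 (2015).
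\bibitem{AD} A. Avila, D. Damanik, \emph{Generic singular spectrum for ergodic Schr\"odinger operators}, Duke Math. J. 130 (2005).
\bibitem{AFK} A. Avila, B. Fayad, R. Krikorian, \emph{A KAM scheme for $SL(2,\R)$ cocycles with Liouvillean frequencies}, Geom. Funct. Anal. 21 (2011).
\bibitem{AK1} A. Avila, R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006).
\bibitem{AK2} A. Avila, R. Krikorian, \emph{Monotonic cocycles}, Invent. Math. 202 (2015).
\bibitem{CLW} A. Cai, H. Lv, Z. Wang, \emph{Quantitative reducibility of $C^k$ quasi-periodic cocycles}, Ergodic Theory Dynam. Systems (2025).
\bibitem{CGYZ} H. Cheng, L. Ge, J. You, Q. Zhou, \emph{Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications}, Adv. Math. 409 (2022).
\bibitem{DF} D. Damanik, J. Fillman, \emph{One-dimensional ergodic Schr\"odinger operators I, II}, Amer. Math. Soc., 2022 and 2024.
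\bibitem{DeS} P. Deift, B. Simon, \emph{Almost periodic Schr\"odinger operators III. The absolutely continuous spectrum in one dimension}, Comm. Math. Phys. 90 (1983).
\bibitem{DS} E. Dinaburg, Ya. Sinai, \emph{The one-dimensional Schr\"odinger equation with a quasiperiodic potential}, Funct. Anal. Appl. 9 (1975).
\bibitem{E} L. H. Eliasson, \emph{Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992).
\bibitem{HY} X. Hou, J. You, \emph{Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems}, Invent. Math. 190 (2012).
\bibitem{KXZ} N. Karaliolios, X. Xu, Q. Zhou, \emph{Anosov--Katok constructions for quasi-periodic $SL(2,\R)$ cocycles}, arXiv:2012.11069.
\bibitem{Kim} D. H. Kim, \emph{The shrinking target property of irrational rotations}, Nonlinearity 20 (2007).
\bibitem{KWYZ} R. Krikorian, J. Wang, J. You, Q. Zhou, \emph{Linearization of quasiperiodically forced circle flows beyond Brjuno condition}, Comm. Math. Phys. 358 (2018).
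\bibitem{LS} Y. Last, B. Simon, \emph{Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent. Math. 135 (1999).
\bibitem{S} B. Simon, \emph{Kotani theory for one dimensional stochastic Jacobi matrices}, Comm. Math. Phys. 89 (1983).
\bibitem{Z} A. Zygmund, \emph{Trigonometric series}, Cambridge University Press, 1959.
\end{thebibliography}

\end{document}
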